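\documentclass[titlepage,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{thm}{}[section]

\title{Disjoint paths in digraphs with bounded stability number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$ vertex-disjoint paths problem asks whether $k$ given pairs of vertices of a digraph can be joined by pairwise disjoint directed paths. Chudnovsky, Scott and Seymour solved it in polynomial time, for fixed $k$, in digraphs that come partitioned into a bounded number of semicomplete digraphs. They asked about digraphs with bounded stability number, where they suspected NP-completeness. We solve the problem in time $f(k,\alpha)\,n^{O(k\alpha^4)}$ in $n$-vertex digraphs with stability number at most $\alpha$. For fixed $k$ and $\alpha$ it remains polynomial when each path has its own length bound. We also show that for fixed $\alpha\ge3$ the exponent cannot be reduced to $o(k/\log k)$, unless the exponential time hypothesis fails.
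\end{abstract}

\section{Introduction}

Our digraphs are finite and have no loops or parallel edges, though both $uv$ and $vu$ may be edges. Paths are directed. A {\em problem instance} $(G,s_1,t_1,\ldots,s_k,t_k)$ consists of a digraph and $2k$ distinct vertices of it, and we write $n=|V(G)|$. A {\em linkage} for the instance is a family $L=(P_1,\ldots,P_k)$ of pairwise vertex-disjoint paths, its {\em members}, where $P_i$ runs from $s_i$ to $t_i$. The set of vertices it uses is $V(L)$. Deciding whether a linkage exists is the {\em $k$ vertex-disjoint paths problem}, which Fortune, Hopcroft and Wyllie~\cite{FHW} proved NP-complete already for $k=2$.

Two vertices are {\em neighbours} if some edge joins them, in either direction. A set is {\em stable} if it contains no two neighbours, and the {\em stability number} of a digraph is the largest size of a stable set. A digraph is {\em semicomplete} if every two vertices are neighbours, and a {\em tournament} if every two are joined by exactly one edge. In semicomplete digraphs the problem was solved in polynomial time by Bang-Jensen and Thomassen~\cite{BT} for $k=2$, and by Chudnovsky, Scott and Seymour~\cite{CSS1} for every fixed $k$. The latter authors then proved~\cite{CSS2}:

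\begin{thm}\label{old}
For fixed $k$ and $c$, the $k$ vertex-disjoint paths problem can be solved in polynomial time if $G$ is supplied with a partition of its vertex set into $c$ sets that induce semicomplete digraphs. For large $c,k$ the exponent is about $4(ck)^5$.
\end{thm}

Such a digraph has stability number at most $c$, and they asked whether bounded stability number is enough. For edge-disjoint paths it is, by a theorem of Fradkin and Seymour~\cite{FS}. For vertex-disjoint paths, NP-completeness was suspected in~\cite{CSS2} even for stability number two, and the question was still listed as open by Gomes, Lopes and Sau~\cite{GLS} in 2025. Our main result answers it. (Throughout, $f$ denotes a computable function, not always the same one, and the constants hidden by $O(\cdot)$ are absolute.)

\begin{thm}\label{main}
Given a problem instance in which $G$ has stability number at most $\alpha$, one can find a linkage with as few vertices as possible, or decide that there is no linkage, in time $f(k,\alpha)\,n^{O(k\alpha^4)}$.
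\end{thm}

This covers more digraphs than \ref{old}, even for $\alpha=2$, because triangle-free graphs can have large chromatic number. In the setting of \ref{old} it removes the need to know the partition, and lowers the order of the exponent from $k^5c^5$ to $kc^4$.

For semicomplete digraphs, the algorithm of~\cite{CSS1} can also bound the length of each path separately. This was left open in~\cite{CSS2} for the digraphs of \ref{old}. We obtain it for all digraphs with bounded stability number, although with a much larger exponent than in \ref{main}:

\begin{thm}\label{lengths}
For fixed $k$ and $\alpha$ there is a polynomial-time algorithm that, given a problem instance in which $G$ has stability number at most $\alpha$, and integers $x_1,\ldots,x_k$, decides whether there is a linkage $(P_1,\ldots,P_k)$ with $|V(P_i)|\le x_i$ for all $i$.
\end{thm}

Must the exponent in \ref{main} grow with $k$? Gomes, Lopes and Sau~\cite{GLS} showed that the problem of \ref{old} is W[1]-hard with parameter $k+c$. We show that this is so with $c$ fixed:

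\begin{thm}\label{hard}
The $k$ vertex-disjoint paths problem is W[1]-hard with parameter $k$, even if $G$ is supplied with a partition of its vertex set into three sets that induce tournaments. Unless the exponential time hypothesis fails, it cannot be solved for such digraphs in time $f(k)\,n^{o(k/\log k)}$.
\end{thm}

So, under that hypothesis, for each fixed $\alpha\ge3$ the exponent in \ref{main} is optimal up to a factor $O(\log k)$ times a constant depending on $\alpha$. We do not know its correct dependence on $\alpha$, or whether the problem is fixed-parameter tractable when $\alpha\le2$. The factor $f(k,\alpha)$ comes from Ramsey's theorem and is enormous.

\section{Doing without cliques}

Let $L$ be a linkage with as few vertices as possible. We take from~\cite{CSS1,CSS2} the plan of assembling $L$ one vertex at a time. At each moment, the part $B$ assembled so far should consist of boundedly many subpaths, so that their ends can be recorded. There should also be a set $D$ with $D\cap V(L)=B$, belonging to a short list that can be computed without knowing $L$. Anything built inside $D$ then avoids the part of $L$ still to come.

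In~\cite{CSS2} each clique of the partition is swept in order. If no clique can be advanced, the obstructions form a cycle, along which $L$ can be rerouted and shortened. We use the same scheme of proof. But it relies on the edges that run back from late to early vertices of a path within one clique, and we need a substitute for them.

Take a maximum stable set of the vertex set of a member of $L$, and suppose it lies in a short stretch of that path. Every vertex well after the stretch has an edge into the set, and every vertex well before it has an edge from the set. If we have two such stretches, we can enter the first, walk along the path to the second, and leave from there. This idea gives a partition of $V(L)$ into boundedly many classes, in each of which there are many routes back from late vertices to early ones (\ref{classes}).

There is a danger of circularity here. To get $N$ routes we need far more than $N$ classes, and a cycle of obstructions through all the classes is too long to untangle with only $N$ routes. The stability number helps a second time, by letting us shorten the cycle to length at most $2\alpha+1$.

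We also want to keep the number of classes out of the exponent. It turns out that $2\alpha$ small sets of vertices determine $B$ up to boundedly many errors, and the errors can be guessed cheaply. The price is that the sets $D$ are not nested, whereas the auxiliary digraph of~\cite{CSS2} needs them to be. So we use no auxiliary digraph. Instead we break ties to make the optimal linkage unique, and store actual partial solutions.

\section{Rerouting}

Until the end of section 7 we fix a problem instance in which $G$ has stability number at most $\alpha$. All linkages are for this instance, and $L=(P_1,\ldots,P_k)$ is one of them. A path is {\em minimal} if no edge of $G$ goes from one of its vertices to a later one other than the next. We call $L$ {\em tight} if no linkage has vertex set properly included in $V(L)$. The members of a tight linkage are minimal.

The {\em path order} on $V(L)$ lists the vertices of $P_1$ in order, then those of $P_2$, and so on. We write $X<Y$ if all of $X$ precedes all of $Y$ in this order. A {\em strand} is a subpath $S$ of a member of $L$, and $s(S),t(S)$ are its first and last vertices. It is {\em from $X$ to $Y$} if $s(S)\in X$ and $t(S)\in Y$. A {\em bundle} is a set of pairwise disjoint strands, and we regard a subset of $V(L)$ as a bundle of one-vertex strands. A strand $S$ {\em sends an edge} to a strand $T$ if $t(S)s(T)$ is an edge of $G$. For bundles, $\cS\Rightarrow\cT$ means that every member of $\cS$ sends an edge to every member of $\cT$.

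We begin with a variant of a lemma from~\cite{CSS2}.

\begin{thm}\label{disjoint}
Let $\cS_1,\ldots,\cS_p$ be bundles, each of size at least $pr$. Then we can choose $r$ members from each so that the $pr$ chosen strands are pairwise disjoint.
\end{thm}
\Proof Call a bundle unfinished while fewer than $r$ of its members have been chosen. Among the remaining members of unfinished bundles, choose one, $S$, that ends earliest in the path order. Discard from each unfinished bundle the members that meet $S$, and repeat. A discarded strand contains $t(S)$, so each bundle loses at most one member at each step. There are only $pr$ steps, so no unfinished bundle is exhausted. This proves \ref{disjoint}.~\bbox

Let $\mu=4k+1$. All our reroutings come from the following.

\begin{thm}\label{route}
Let $p\ge2$, and let $\cS_1,\ldots,\cS_p$ be disjoint nonempty bundles whose members, called {\em nodes}, are all pairwise disjoint. Suppose that
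\begin{itemize}
\item $\cS_p\Rightarrow\cS_1$; and
\item for $1\le j<p$, each member of $\cS_j$ sends edges to at least $\mu$ members of $\cS_{j+1}$, and each member of $\cS_{j+1}$ receives edges from at least $\mu$ members of $\cS_j$.
\end{itemize}
Then there is a linkage $(P_1',\ldots,P_k')$ whose vertex set is a proper subset of $V(L)$. Moreover, $P_i'=P_i$ if $P_i$ includes at most one node; and otherwise $P_i'$ arises from $P_i$ by replacing the vertices strictly between its first and last nodes with the vertices of at most $2p$ nodes.
\end{thm}
\Proof Reserve the first and last node of each member of $L$ that includes a node. Reserve one further node $S^*$, which is possible since $|\cS_2|\ge\mu>2k$.

Consider in turn each $P_i$ that includes at least two nodes, and let $F,F'$ be its first and last. Form a sequence of nodes starting from $F$, each in the bundle after that of its predecessor and receiving an edge from it, and stop on reaching $\cS_p$. Similarly form a sequence backwards from $F'$, stopping on reaching $\cS_1$. At each step choose a node that is neither reserved nor previously chosen. This is possible: there are at most $2k$ sequences, each taking at most one node from each bundle, so at most $(2k+1)+(2k-1)<\mu$ nodes of the relevant bundle are unavailable.

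Since $\cS_p\Rightarrow\cS_1$, the two sequences combine into a path from $s(F)$ to $t(F')$. Substitute it for the subpath of $P_i$ with these ends. The parts of $L$ that we retain meet no chosen node, so the new paths are pairwise disjoint; and none of them meets $S^*$. This proves \ref{route}.~\bbox

Let $\lambda,N\ge1$ be integers, and let $m=2\alpha\lambda$. For $Z\subseteq V(G)$, let $\Gamma^+(Z)$ be the set of vertices of $G$ with at least $\lambda$ in-neighbours in $Z$, and let $\Gamma^-(Z)$ be the set with at least $\lambda$ out-neighbours in $Z$. A {\em gate} from a bundle $\cS$ to a bundle $\cT$ is a triple $(Z,\cU,Z')$ such that
\begin{itemize}
\item $Z,Z'$ are $m$-element subsets of $V(L)$, called the {\em posts}, with $\cS\Rightarrow Z$ and $Z'\Rightarrow\cT$; and
\item $\cU$ is a bundle of $N$ strands, each from $\Gamma^+(Z)$ to $\Gamma^-(Z')$.
\end{itemize}
A {\em ring} is a cyclic sequence of bundles $\cS_1,\ldots,\cS_p$, each of size $N$, where $2\le p\le9\alpha$, together with a gate from $\cS_j$ to $\cS_{j+1}$ for each $j$ for which $\cS_j\Rightarrow\cS_{j+1}$ fails. We require that the posts of these gates are all pairwise disjoint, but impose no other disjointness. Say $L$ is {\em ring-free} (for $\lambda,N$) if its members are minimal and there is no ring.

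\begin{thm}\label{noring}
If $\lambda=2\mu$ and $N=72\alpha m$, then every tight linkage is ring-free.
\end{thm}
\Proof Suppose $L$ is tight and has a ring. The posts contain at most $18\alpha m$ vertices in total, and there are at most $18\alpha$ bundles among $\cS_1,\ldots,\cS_p$ and the bundles $\cU$ of the gates. Delete from each of these bundles the members that meet a post. At least $54\alpha m$ members of each remain. By \ref{disjoint} we can keep $3m$ members of each, all pairwise disjoint.

Now consider a gate $(Z,\cU,Z')$. Call $U\in\cU$ {\em incident} with the in-neighbours of $s(U)$ in $Z$ and with the out-neighbours of $t(U)$ in $Z'$. For as long as possible, delete either a vertex of $Z\cup Z'$ incident with fewer than $\mu$ remaining strands, or a strand incident with fewer than $\mu$ remaining vertices in one of the two posts. A strand is deleted only after it has lost more than $\lambda-\mu=\mu$ incidences, and deleting a vertex destroys fewer than $\mu$ incidences. So fewer than $2m$ strands are deleted, and some strand survives. Consequently each of $Z,\cU,Z'$ retains at least $\mu$ members.

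Insert what is left of each gate, as three consecutive bundles, at its place in the ring. Every bundle of the new cyclic sequence has size at least $\mu$, and $\cS_1\Rightarrow\cT$ where $\cT$ is the bundle following $\cS_1$. So after a cyclic renumbering, \ref{route} applies and contradicts tightness. This proves \ref{noring}.~\bbox

\section{The key lemma}

In sections 4--6, $\lambda$ and $N$ are arbitrary, and the members of $L$ are assumed to be minimal. Here is our substitute for a partition into cliques. Define $c_0=0$, and $c_a=(2N+3)(c_{a-1}+1)$ for $a\ge1$.

\begin{thm}\label{classes}
Let $a\ge1$, and let $P$ be a strand such that $V(P)$ includes no stable set of size $a+1$. Then $V(P)$ can be partitioned into at most $c_a$ classes with the following property. If $b\ge1$, and $X<Y$ are subsets of one class, each of size at least $ba^{N+1}$, then there are $X'\subseteq X$ and $Y'\subseteq Y$ of size $b$, and a bundle $\cW$ of size $N$, such that $Y'\Rightarrow\cW\Rightarrow X'$.
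\end{thm}
\Proof We use induction on $a$. Starting from $s(P)$, cut $P$ into consecutive {\em pieces} $Q_1,Q_2,\ldots$, each as short as possible subject to including a stable set of size $a$, except that the last piece may include no such set. In each piece that includes such a set, give the last vertex the label $0$. If $a=1$ this labels every vertex. If $a\ge2$, the unlabelled part of a piece includes no stable set of size $a$; partition it by the inductive hypothesis, and label its classes from $1,\ldots,c_{a-1}$. Put two vertices of $P$ in the same class if they have the same label and the indices of their pieces are congruent modulo $2N+3$.

Let $b,X,Y$ be as in the statement.
\\
\\
(1) {\em It suffices to treat the case when no piece meets both $X$ and $Y$, and $|X|,|Y|\ge ba^N$.}
\\
\\
Since $X<Y$, at most one piece meets both. Suppose one does. Then the label of the class is not $0$, and $a\ge2$. If this piece contains at least $b(a-1)^{N+1}$ vertices of each of $X,Y$, the inductive hypothesis gives the result. Otherwise, remove from one of $X,Y$ its fewer than $b(a-1)^{N+1}$ vertices in the piece. Since $a^{N+1}-(a-1)^{N+1}\ge a^N$, this proves (1).

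\bigskip
By (1) and the definition of the classes, at least $2N+2$ pieces lie between $X$ and $Y$. Ignoring the first and last of them, choose stable sets $I_1<\cdots<I_{2N}$ of size $a$ in distinct pieces. Every vertex of $X\cup Y$ has a neighbour in each $I_j$, for otherwise $I_j$ could be enlarged. These neighbours are not consecutive with it on $P$, and $P$ is minimal. Hence every vertex of $Y$ has an out-neighbour in each $I_j$, and every vertex of $X$ has an in-neighbour in each $I_j$.

By the pigeonhole principle, there is $Y'\subseteq Y$ of size $b$ whose members have a common out-neighbour $u_j\in I_{2j-1}$ for each $j\le N$. Likewise there is $X'\subseteq X$ of size $b$ whose members have a common in-neighbour $u_j'\in I_{2j}$ for each $j\le N$. Let $\cW$ consist of the strands from $u_j$ to $u_j'$. This proves \ref{classes}.~\bbox

Apply \ref{classes} to each member of $L$ with $a=\alpha$. This partitions $V(L)$ into at most $c=kc_\alpha$ {\em classes}, which we now fix.

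Call two disjoint sets $X,X'$ {\em homogeneous} if $X\Rightarrow X'$, or $X'\Rightarrow X$, or no edge joins them. By the bipartite Ramsey theorem, applied to one pair after another, there is $b\ge N$ such that any $c$ or fewer disjoint $b$-element subsets of $V(L)$ have $N$-element subsets that are pairwise homogeneous. Let $M=b\alpha^{N+1}+1$.

An {\em anchor} is a set $K$ of $2M+m$ vertices in one class, such that there is an edge from each of its vertices to every earlier one in the path order. Its first $M$ vertices form its {\em bottom}, the next $m$ its {\em core} $Z(K)$, and the last $M$ its {\em top}. There is a number $q$ such that
\begin{center}
\em every set of $q$ vertices of $V(L)$ includes an anchor.
\end{center}
To see this, pass to a large subset of one class, and then to alternate vertices of that subset. Ramsey's theorem gives $2M+m$ pairwise neighbours among them, and minimality directs the edges. The numbers $c,b,M,q$ are computable from $k,\alpha,\lambda,N$.

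An anchor $K$ {\em feeds} an anchor $K'$ if there are $N$ disjoint strands from $\Gamma^+(Z(K))$ to $\Gamma^-(Z(K'))$. Now we can prove the key lemma.

\begin{thm}\label{key}
If $L$ is ring-free, there is an enumeration $v_1,\ldots,v_\ell$ of $V(L)$ such that, for $0\le h\le\ell$, no anchor included in $\{v_1,\ldots,v_h\}$ feeds an anchor included in $\{v_{h+1},\ldots,v_\ell\}$.
\end{thm}
\Proof Call $B\subseteq V(L)$ {\em acceptable} if it meets each class in an initial segment of that class, in the path order, and no anchor included in $B$ feeds one included in $V(L)\setminus B$. The empty set is acceptable. So it is enough to show that an acceptable set $B\ne V(L)$ can be enlarged by one vertex to another acceptable set. Suppose not, and let $A=V(L)\setminus B$.
\\
\\
(1) {\em For some $p\ge1$ there are distinct classes $C_1,\ldots,C_p$ and anchors $K_i,K_i'\subseteq C_i$, such that $K_i$ is included in $B$ except for its last vertex, $K_i'\subseteq A$, and $K_i$ feeds $K'_{i+1}$. (Subscripts are modulo $p$.)}
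\\
\\
Let $C$ be a class that meets $A$, and let $r$ be the first vertex of $C\cap A$. Since $B\cup\{r\}$ is not acceptable, some anchor $K\subseteq B\cup\{r\}$ feeds an anchor $K'\subseteq A\setminus\{r\}$. Since $B$ is acceptable, $r\in K$; so $K\subseteq C$, and $r$ is the last vertex of $K$. The class including $K'$ also meets $A$. Repeating the argument with that class, and so on, we eventually revisit a class. This proves (1).

\bigskip
The $2p$ cores of these anchors are pairwise disjoint, since $Z(K_i)\subseteq B\cap C_i$ and $Z(K_i')\subseteq A\cap C_i$. The top of $K_i$ has $M-1$ vertices in $B\cap C_i$, and they precede the bottom of $K_i'$. By \ref{classes} there are a $b$-element subset $X_i$ of the top of $K_i$, a $b$-element subset $Y_i$ of the bottom of $K_i'$, and a bundle $\cW_i$ of size $N$, with
$$Y_i\Rightarrow\cW_i\Rightarrow X_i.$$
Shrink all the sets $X_i,Y_i$ to size $N$, in such a way that $X_1,\ldots,X_p$ are pairwise homogeneous. Since $K_i$ feeds $K'_{i+1}$, there is a gate from $X_i$ to $Y_{i+1}$ with posts $Z(K_i)$ and $Z(K'_{i+1})$.

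Let $J$ be the digraph on $\{1,\ldots,p\}$ in which $ij$ is an edge if $j=i+1$ (modulo $p$) or $X_i\Rightarrow X_j$. If $p=1$ we let $J$ have a loop. Take a shortest directed cycle of $J$.
\\
\\
(2) {\em This cycle has length at most $2\alpha+1$.}
\\
\\
Otherwise it has $\alpha+1$ pairwise nonconsecutive vertices. No edge of $J$ joins two of them, since that would give a shorter cycle. By homogeneity, no edge of $G$ joins two of the corresponding sets $X_i$. Taking a vertex from each gives a stable set of size $\alpha+1$, which is impossible. This proves (2).

\bigskip
List the sets $X_i$ in their order around the cycle. Whenever $ij$ is an edge of the cycle and $X_i\Rightarrow X_j$ fails, we have $j=i+1$. In this case insert $Y_j$ and $\cW_j$ between $X_i$ and $X_j$, and use the gate from $X_i$ to $Y_j$. The result has at least two bundles and at most $3(2\alpha+1)\le9\alpha$, and so is a ring, a contradiction. This proves \ref{key}.~\bbox

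\section{Recognizing the past}

In this section $L$ is ring-free, and $v_1,\ldots,v_\ell$ is as in \ref{key}. Let $B_h=\{v_1,\ldots,v_h\}$ and $A_h=V(L)\setminus B_h$. We need to tell $B_h$ from $A_h$ using only a few vertices of $L$.

\begin{thm}\label{few}
Let $0\le h\le\ell$, and let $K$ be an anchor. If $K\subseteq B_h$ then $|\Gamma^+(Z(K))\cap A_h|<q$; and if $K\subseteq A_h$ then $|\Gamma^-(Z(K))\cap B_h|<q$.
\end{thm}
\Proof If the first assertion fails, $\Gamma^+(Z(K))\cap A_h$ includes an anchor $K'$. Each vertex in the top of $K'$ lies in $\Gamma^-(Z(K'))$, since $m\ge\lambda$. These $M\ge N$ vertices, viewed as strands, show that $K$ feeds $K'$, contrary to \ref{key}. The second assertion follows in the same way, using the bottom of an anchor included in $\Gamma^-(Z(K))\cap B_h$. This proves \ref{few}.~\bbox

A {\em plus-set} is a union of at most $\alpha$ sets $\Gamma^+(Z)$, where each $Z$ is an $m$-element subset of $V(G)$. A {\em minus-set} is defined in the same way from $\Gamma^-$. These definitions do not involve $L$.

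\begin{thm}\label{approx}
For $0\le h\le\ell$ there are a plus-set $D_h^+$ and a minus-set $D_h^-$, with $D_0^+=D_\ell^-=\emptyset$, such that
\begin{itemize}
\item $D_h^+\cap V(L)$ differs from $B_h$, and $D_h^-\cap V(L)$ differs from $A_h$, each in at most $4\alpha q$ vertices; and
\item there do not exist $\alpha^2N$ disjoint strands from $D_h^+$ to $D_h^-$.
\end{itemize}
\end{thm}
\Proof Let $R_1=B_h$. Given $R_i$, stop if $|R_i|<q$. Otherwise let $T_i$ consist of the last $q$ vertices of $R_i$ in the enumeration $v_1,\ldots,v_\ell$. Choose an anchor $K_i\subseteq T_i$, with core $Z_i$, and put
$$R_{i+1}=R_i\setminus\bigl(T_i\cup\Gamma^+(Z_i)\cup\Gamma^-(Z_i)\bigr).$$
(1) {\em At most $\alpha$ anchors are chosen.}
\\
\\
Suppose $Z_1,\ldots,Z_{\alpha+1}$ exist. They are disjoint, and for $i<j$ each vertex of $Z_j$ has fewer than $2\lambda$ neighbours in $Z_i$. Since $|Z_i|=2\alpha\lambda$, we can choose a vertex from each of $Z_{\alpha+1},Z_\alpha,\ldots,Z_1$ in turn so as to form a stable set, a contradiction. This proves (1).

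\bigskip
Let $D_h^+$ be the union of the sets $\Gamma^+(Z_i)$. By \ref{few}, $|D_h^+\cap A_h|\le\alpha q$. All of $R_i\setminus T_i$ precedes $T_i$ in the enumeration. So \ref{few}, applied just before the first vertex of $T_i$, shows that fewer than $q$ vertices of $R_i\setminus T_i$ lie in $\Gamma^-(Z_i)$. Thus at most $2q$ vertices of $R_i\setminus R_{i+1}$ lie outside $D_h^+$. Counting also the final set $R_i$, we get $|B_h\setminus D_h^+|\le(2\alpha+1)q$. This gives the first bullet for $D_h^+$.

Construct $D_h^-$ symmetrically from at most $\alpha$ anchors included in $A_h$, always taking the first $q$ remaining vertices, and exchanging $\Gamma^+$ with $\Gamma^-$. If there were $\alpha^2N$ disjoint strands from $D_h^+$ to $D_h^-$, then $N$ of them would show that an anchor included in $B_h$ feeds one included in $A_h$, contrary to \ref{key}. This proves \ref{approx}.~\bbox

To correct the errors we use the universal sets of Naor, Schulman and Srinivasan~\cite{NSS}:

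\begin{thm}\label{universal}
Given an $n$-element set and an integer $d\ge1$, one can construct in time $2^{O(d)}n^{O(1)}$ a family $\mathcal F$ of subsets with the following property. Whenever $X,Y$ are disjoint subsets with $|X\cup Y|\le d$, some member of $\mathcal F$ includes $X$ and is disjoint from $Y$.
\end{thm}

Take such a family for $V(G)$, with $d=16\alpha q+1$. Let $\cD$ consist of all sets $I\cup(F\setminus O)$, where $F\in\mathcal F$ and
$$I=(D_1\cap D_2)\setminus(D_3\cup D_4),\qquad O=(D_3\cap D_4)\setminus(D_1\cup D_2)$$
for some plus-sets $D_1,D_2$ and minus-sets $D_3,D_4$. We can construct $\cD$ without knowing $L$, in time $2^{O(d)}n^{O(\alpha m)}$.

For $E\subseteq V(L)$, let $L[E]$ be the union of all strands with vertex set included in $E$. Let $w=2(\alpha^2N+k)$.

\begin{thm}\label{sequence}
There is a sequence $\emptyset=E_0,E_1,\ldots,E_r=V(L)$ with $r\le n^2$, in which consecutive terms differ in at most one vertex, such that for each $j$:
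\begin{itemize}
\item $L[E_j]$ has at most $w$ components; and
\item $E_j=D\cap V(L)$ for some $D\in\cD$.
\end{itemize}
\end{thm}
\Proof Let $I_h=D_h^+\setminus D_h^-$ and $O_h=D_h^-\setminus D_h^+$. For $h<\ell$, consider the maximal strands that avoid $O_h$, and let $B_h'$ be the set of vertices of those that meet $I_h$. Thus $B_0'=\emptyset$. Let $B_\ell'=V(L)$. For every $h$, the set $B_h'$ includes $I_h\cap V(L)$ and avoids $O_h$.

All but at most $k$ components of $L[B_h']$ are followed on $L$ by a vertex of $O_h$. Adding these vertices to them gives disjoint strands, each of which includes a strand from $D_h^+$ to $D_h^-$. By \ref{approx}, $L[B_h']$ has at most $w/2$ components.

For $0\le h<\ell$, pass from $B_h'$ to $B_{h+1}'$ in $\ell$ steps, by correcting the membership of one vertex at a time, in the path order. This defines the sequence. An intermediate set $E$ agrees with $B_{h+1}'$ on an initial segment of the path order, and with $B_h'$ on the rest. So $L[E]$ has at most $w$ components.

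Let $I=I_h\cap I_{h+1}$ and $O=O_h\cap O_{h+1}$. Then $E$ includes $I\cap V(L)$ and avoids $O$. A vertex of $V(L)$ outside $I\cup O$ is either $v_{h+1}$, or is misclassified by one of $D_h^+,D_h^-,D_{h+1}^+,D_{h+1}^-$. By \ref{approx} there are at most $d$ such vertices. Choose $F\in\mathcal F$ that agrees with $E$ on them. Then $D=I\cup(F\setminus O)$ belongs to $\cD$, and $D\cap V(L)=E$. This proves \ref{sequence}.~\bbox

\section{The algorithm}

A {\em fragment} is a subdigraph of $G$, possibly null, that is a disjoint union of at most $w$ paths. Its {\em type} records, for each of these paths, the first vertex, the last vertex and the number of vertices. There are at most $(n+1)^{3w}$ types. We regard a linkage as a fragment.

Number the vertices and edges of $G$ together as $g_1,g_2,\ldots$, and give a fragment $F$ the {\em weight}
$$|V(F)|+\sum_{g_j\in V(F)\cup E(F)}2^{-j}.$$
Distinct fragments have distinct weights, and a fragment with fewer vertices is lighter.

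\begin{thm}\label{list}
In time $f(k,\alpha,\lambda,N)\,n^{O(w+\alpha m)}$ one can compute a list of fragments that contains every ring-free linkage that is the lightest of its type.
\end{thm}
\Proof Let $\cL_0$ contain only the null fragment. Given $\cL_j$, call a fragment a {\em candidate} if it is a member of $\cL_j$, or arises from one by deleting a vertex, or arises from one by adding a vertex and at most two edges incident with that vertex. For each $D\in\cD$ and each type, put into $\cL_{j+1}$ the lightest candidate of that type with vertex set included in $D$, if there is one. The list is the union of $\cL_0,\ldots,\cL_{n^2}$. Each $\cL_j$ has at most $|\cD|(n+1)^{3w}$ members, so the running time is as claimed.

Let $L$ be ring-free and the lightest of its type, and let $E_0,\ldots,E_r$ be as in \ref{sequence}. We show by induction that $L[E_j]\in\cL_j$. This holds for $j=0$. If it holds for $j-1$, then $L[E_j]$ is a candidate when $\cL_j$ is formed. Choose $D\in\cD$ with $D\cap V(L)=E_j$. Suppose there is a lighter fragment $F$ of the same type as $L[E_j]$, with $V(F)\subseteq D$. Then $F$ avoids $V(L)\setminus E_j$. So we may replace each component of $L[E_j]$ by the path of $F$ with the same ends, obtaining a lighter linkage of the same type as $L$. This is impossible, and so $L[E_j]\in\cL_j$. Taking $j=r$, this proves \ref{list}.~\bbox

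\noindent{\bf Proof of \ref{main}.}\ \ Take $\lambda=8k+2$, $m=2\alpha\lambda$ and $N=72\alpha m$, and compute the list of \ref{list}. Return the lightest linkage on it, or report that it contains none. If any linkage exists, the lightest one has as few vertices as possible. It is therefore tight, and so is ring-free by \ref{noring}, and appears on the list. Since $w=288\alpha^4\lambda+2k$ and $\alpha m=2\alpha^2\lambda$, the exponent is $O(k\alpha^4)$. This proves \ref{main}.~\bbox

The same proof finds a cheapest linkage when the vertices have positive integer costs. We just replace $|V(F)|$ by the total cost in the definition of weight; a cheapest linkage is still tight.

\section{Individual lengths}

The rerouting in \ref{noring} saves vertices overall, but may lengthen one of the paths, because strands can be long. To prove \ref{lengths} we replace long strands by short ones. A bundle is {\em thin} if each of its members has at most two vertices.

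\begin{thm}\label{thin}
For each $b_0\ge1$ there is $b_1$, depending only on $b_0,k,\alpha$, with the following property. Suppose the members of $L$ are minimal, and $\cS$ is a bundle of size at least $b_1$. Then there are thin bundles $\cT_1\Rightarrow\cdots\Rightarrow\cT_r$ of size $b_0$, where $1\le r\le\alpha+1$, such that each member of $\cT_1$ starts where some member of $\cS$ starts, and each member of $\cT_r$ ends where some member of $\cS$ ends.
\end{thm}
\Proof Let $u=\alpha b_0$, $u'=2u(\alpha2^u+1)$ and $b_1=2k(\alpha+1)u'$. Pass to the members of $\cS$ on a suitable member of $L$, and then to alternate ones. We obtain disjoint subsets $\cS_1,\ldots,\cS_{\alpha+1}$ of $\cS$, each of size $u'$, such that for $i<j$ the strands of $\cS_j$ come before those of $\cS_i$, and no edge of that member of $L$ joins two of the strands.

For $j=1,2,\ldots$ we construct a thin bundle $\cR_j$ of size $u$, and denote the set of last vertices of its members by $Z_j$. For $S\in\cS_j$, let $z$ be the last vertex of $S$ such that either $z=s(S)$, or $z$ has $b_0$ in-neighbours in one of $Z_1,\ldots,Z_{j-1}$. Record a {\em reason} for $z$: either the fact that $z=s(S)$, or a set of $b_0$ such in-neighbours. Let $S'$ be the strand formed by $z$ together with, if $z\ne t(S)$, the next vertex. There are at most $\alpha2^u+1$ reasons. So some $u$ of the strands $S'$ have the same reason and the same number of vertices, and we let them form $\cR_j$.

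Either every member of $\cR_j$ starts where a member of $\cS$ starts, or $\cT\Rightarrow\cR_j$ for some $b_0$-element subset $\cT$ of an earlier $\cR_i$. If the members of $\cR_j$ have one vertex each, they end where members of $\cS$ end. Then we obtain the required sequence by following the reasons back from $\cR_j$.

So we may assume that for all $j\le\alpha+1$ the members of $\cR_j$ have two vertices. Let $i<j$. By the choice of $z$, each vertex of $Z_j$ has fewer than $b_0$ in-neighbours in $Z_i$; and by minimality it has no out-neighbour there. Since $|Z_i|=\alpha b_0$, we can choose vertices from $Z_{\alpha+1},\ldots,Z_1$ in turn to form a stable set, a contradiction. This proves \ref{thin}.~\bbox

Call $L$ {\em frugal} if there is no linkage $(P_1',\ldots,P_k')$ with vertex set properly included in $V(L)$ and with $|V(P_i')|\le|V(P_i)|$ for all $i$.

\begin{thm}\label{frugal}
There are $\lambda,N$, computable from $k,\alpha$, for which every frugal linkage is ring-free.
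\end{thm}
\Proof Let $p_0=36\alpha(\alpha+1)$, $r=4p_0+\mu$ and $b_0=kp_0r$. Let $\lambda$ be the number $b_1$ of \ref{thin}, and let $N=4^m\lambda$, where $m=2\alpha\lambda$. Let $L$ be frugal; then its members are minimal. Suppose it has a ring.

In each gate $(Z,\cU,Z')$ there are $\lambda$ members of $\cU$ whose first vertices have the same in-neighbours in $Z$, and whose last vertices have the same out-neighbours in $Z'$. Keep only these strands and these neighbours, and insert the three resulting bundles into the ring. We obtain a cyclic sequence of at most $36\alpha$ bundles, each of size at least $\lambda$, in which the relation $\Rightarrow$ holds from each to the next. Replace each bundle by the sequence given by \ref{thin}. Now there are $p\le p_0$ thin bundles of size $b_0$, with the same property.

Shrink each bundle to size $p_0r$ so that it lies on one member of $L$. Then by \ref{disjoint} shrink each to size $r$, so that all the strands are disjoint, and apply \ref{route}. If $P_i$ includes a node then it includes at least $r$. So it has at least $r-2\ge4p$ vertices between its first and last nodes, and these are replaced by at most $4p$ vertices. No path gets longer, contrary to frugality. This proves \ref{frugal}.~\bbox

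\noindent{\bf Proof of \ref{lengths}.}\ \ Take $\lambda,N$ from \ref{frugal}, and look for a suitable linkage on the list of \ref{list}. If some linkage satisfies the bounds, then the lightest one that does is frugal and is the lightest of its type. So it appears on the list. This proves \ref{lengths}.~\bbox

\section{A lower bound}

A {\em constraint system} consists of some variables with values in $\{1,\ldots,d\}$, and $g$ constraints, each listing the allowed pairs of values for two distinct variables. Satisfiability is W[1]-hard with parameter $g$, since it includes the clique problem. We use the following consequence of a theorem of Marx~\cite{Marx}; see also~\cite{CDNW}.

\begin{thm}\label{marx}
Unless the exponential time hypothesis fails, satisfiability of constraint systems cannot be decided in time $f(g)\,d^{o(g/\log g)}$.
\end{thm}

The idea of choosing a value by letting a path jump between two parallel lines comes from Slivkins~\cite{Slivkins}. It is also used in~\cite{GLS}, where the number of tournaments grows with the parameter.

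\bigskip
\noindent{\bf Proof of \ref{hard}.}\ \ Take a constraint system in which every variable occurs in a constraint. In each constraint, replace one variable by a new copy of it, and add a constraint making the two equal. This doubles $g$, and allows us to assume that the variables are divided into {\em left} and {\em right}, with each constraint involving one of each.

For each variable $a$ we make a {\em gadget}. Start with three disjoint paths
$$X:\ x_1,\ldots,x_{d+1};\qquad U:\ u_0,U_1,u_1,U_2,\ldots,U_d,u_d;\qquad Y:\ y_0,\ldots,y_d.$$
Here the {\em block} $U_i$ consists of one vertex $z(a,i,e)$ for each constraint $e$ involving $a$, in some order. Make each of these paths into a tournament by directing all missing edges backwards. Within such a tournament, a path from one vertex to a later one must use all the vertices between them.

Add a vertex $s_a$ with an edge to every vertex of $X$, and a vertex $t_a$ with an edge from every vertex of $Y$. For $1\le i\le d$, add the edges
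$$u_{i-1}y_i,\qquad x_iu_i,\qquad x_{i+1}y_{i-1}.$$
The gadget has three terminal pairs: $(u_0,y_d)$, $(x_1,u_d)$ and $(s_a,t_a)$.
\\
\\
(1) {\em For each $i$, the three pairs can be linked within the gadget without using $U_i$. Conversely, any such linkage within the gadget uses every vertex of $U$ outside one block.}
\\
\\
For the first claim, follow $U$ from $u_0$ to $u_{i-1}$ and then $Y$ from $y_i$ to $y_d$; follow $X$ from $x_1$ to $x_i$ and then $U$ from $u_i$ to $u_d$; and take the path with vertices $s_a,x_{i+1},y_{i-1},t_a$.

For the second, observe that no edge goes from $Y$ to $U\cup X$, or from $U$ to $X$. So the first path uses some edge $u_{i-1}y_i$, and contains all of $U$ up to $u_{i-1}$ and all of $Y$ from $y_i$ on. The second uses some edge $x_ju_j$, and contains $x_1,\ldots,x_j$ and all of $U$ from $u_j$ on. Hence $j\ge i$. The third cannot use an edge $x_hu_h$, for then $h>j$ and $u_h$ would lie on the second path. So it uses an edge $x_{h+1}y_{h-1}$, where $h+1>j$ and $h-1<i$. Thus $j\le i$. It follows that $i=j$, and only $U_i$ can contain unused vertices of $U$. This proves (1).

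\bigskip
Let $C_1$ be the union of the sets $V(X)\cup\{s_a\}$ over all gadgets. Let $C_2$ be the union of the sets $V(U)$ of the left gadgets and the sets $V(Y)\cup\{t_a\}$ of the right gadgets. Define $C_3$ in the same way with left and right exchanged. Order the gadgets, with the left ones first. Join every two vertices that lie in the same $C_j$ but in different gadgets, by an edge from the earlier gadget to the later.

For each constraint $e$, with left variable $a$ and right variable $a'$, add a {\em test edge} from $z(a,i,e)$ to $z(a',j,e)$ for each allowed pair $(i,j)$. Also add a terminal pair $(s_e,t_e)$. Put $s_e$ in $C_2$, with edges to all gadget vertices of $C_2$; and put $t_e$ in $C_3$, with edges from all gadget vertices of $C_3$. Join the vertices $s_e$ to form a tournament, and do the same for the vertices $t_e$. Now $C_1,C_2,C_3$ induce tournaments and partition the vertex set. There are $k\le7g$ terminal pairs and $O(gd)$ vertices.
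\\
\\
(2) {\em There is a linkage if and only if the constraint system is satisfiable.}
\\
\\
Given a satisfying assignment, use (1) to link each gadget while avoiding the block of the assigned value. Then join each $s_e$ to $t_e$ by a three-edge path through the corresponding test edge.

Conversely, suppose there is a linkage. The three paths of a gadget stay inside it, since they cannot use any $s_e$ or $t_e$, and all edges between gadgets go from earlier to later. By (1) they leave at most one block of $U$ with unused vertices, and we give the variable the index of such a block (any value, if there is none). Each of the $g$ paths from some $s_e$ to $t_e$ must leave $C_2$. It cannot do so by an edge $u_{i-1}y_i$, whose tail is already used, so it does so by a test edge. Both ends of that edge lie in the blocks of the assigned values. Each constraint has at most one such test edge, and has one only if it is satisfied. Since the $g$ paths use distinct test edges, all $g$ constraints are satisfied. This proves (2).

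\bigskip
The construction takes polynomial time and $k=O(g)$. Together with \ref{marx} and the remark before it, this proves \ref{hard}.~\bbox

\end{document}
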